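\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}

\def\HH{\mathbb{H}}
\def\R{\mathbb{R}}
\def\N{\mathbb{N}}
\def\G{\mathcal{G}}
\def\K{\mathcal{K}}
\def\Id{\mathrm{Id}}
\def\eps{\varepsilon}

\title{\textbf{$C^0$-Rigidity of Contact Structures:\\ an $h$-Principle for the Hauptvermutung}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that contractible contact manifolds of any dimension are contactomorphic as soon as they are related by a contact homeomorphism. This follows from an $h$-principle, which shows that the obstruction to approximating a contact homeomorphism by contactomorphisms is homotopy invariant. As a consequence, two contact homotopy spheres are contact homeomorphic exactly when they become contactomorphic after removing a point. In every odd dimension at least five, this gives infinitely many tight contact spheres no two of which are contact homeomorphic. We also prove that closed contact homeomorphic manifolds are bi-Lipschitz equivalent for their Carnot--Carath\'eodory metrics.
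\end{abstract}

\tableofcontents

\section{Introduction}

A homeomorphism $h:M\to M'$ between contact manifolds of dimension $2n+1$ is a \textit{contact homeomorphism} if every point has a neighbourhood on which $h$ is a uniform limit of smooth contact embeddings. This is the local form of the definition used in \cite{SS25}, modelled on the symplectic definition in \cite{BO16}. It allows one to compare two different contact manifolds. We assume nothing about conformal factors or coorientations.

M\"uller and Spaeth \cite{MS14} showed that a diffeomorphism which is a $C^0$-limit of contactomorphisms is a contactomorphism. Later work has asked which properties of submanifolds survive such limits. Legendrians were treated in \cite{DRS24a,DRS24b,St22}, and coisotropic submanifolds in \cite{Us21,AIKL25}. Serraille and Stoki\'c \cite{SS25} proved that characteristic foliations of surfaces survive, while convexity does not. Behind these results lies the contact version of the \textit{Hauptvermutung}: does a contact homeomorphism remember the contact manifold itself? Our first theorem answers this for contractible manifolds, in all dimensions.

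\begin{thm}\label{Thm_Contractible}
Let $h:M\to M'$ be a contact homeomorphism, and let $U\subset M$ be an open set whose inclusion is null-homotopic. For every continuous function $\eps:U\to(0,\infty)$ there is a contactomorphism $f:U\to h(U)$ with $d(f(x),h(x))<\eps(x)$ for all $x\in U$. In particular:
\begin{itemize}
\item[-] Contractible contact manifolds which are contact homeomorphic are contactomorphic.
\item[-] Aspherical contact manifolds which are contact homeomorphic have contactomorphic universal covers.
\end{itemize}
\end{thm}

\noindent The set $U$ need not fit in a Darboux chart, and its contact structure may be tight or overtwisted. For spheres we obtain a complete criterion.

\begin{thm}\label{Thm_Spheres}
Two contact homotopy spheres $\Sigma,\Sigma'$ are contact homeomorphic if and only if $\Sigma\setminus\{pt\}$ and $\Sigma'\setminus\{pt\}$ are contactomorphic.
\end{thm}

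\noindent Fauteux-Chapleau and Helfer \cite[Theorem 4.7]{FH21} proved that for each $n\geq2$ there are infinitely many pairwise non-isomorphic tight contact structures on $\R^{2n+1}$, obtained by removing a point from Brieskorn spheres. Forgetting the coorientation identifies at most two isomorphism classes with each other. Hence the two theorems give:

\begin{cor}
For every $n\geq 2$ there are infinitely many tight contact structures on $\R^{2n+1}$, and infinitely many Brieskorn spheres of dimension $2n+1$, which are pairwise not contact homeomorphic.
\end{cor}

The mechanism behind Theorem \ref{Thm_Contractible} applies to arbitrary contact manifolds. We call $h$ \textit{approximable} on an open set $V$ if, on each compact $K\subset V$, it is a uniform limit of contact embeddings defined near $K$. For a closed manifold $V=M$, this means that $h$ is a $C^0$-limit of contactomorphisms. A \textit{formal approximation} on $V$ assigns to each $v\in V$ a sequence of contact embeddings, defined near $v$ and converging to $h$. The sequences must depend smoothly on $v$, but need not agree where their domains overlap (see Definition \ref{Def_Formal}).

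\begin{thm}\label{Thm_hPrinciple}
Let $h:M\to M'$ be a contact homeomorphism and let $U,V\subset M$ be open.
\begin{enumerate}[label=(\roman*)]
\item The map $h$ is approximable on $V$ if and only if it has a formal approximation on $V$.
\item If $h$ is approximable on $U$, and the inclusion $V\to M$ is homotopic to a map with image in $U$, then $h$ is approximable on $V$.
\end{enumerate}
\end{thm}

\noindent The model for this statement is the smoothing theory of Kirby and Siebenmann \cite{KS77}, which reduces the smooth Hauptvermutung in high dimensions to homotopy theory. We do not decide whether the obstruction vanishes for all closed manifolds, and we do not treat the existence of smoothings of topological contact manifolds. By Theorem \ref{Thm_Spheres}, the first closed case is a question about smooth objects.

\begin{question}
Which contact spheres are determined by the complement of a point?
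\end{question}

\noindent There is no obstruction at all if one asks only for Lipschitz regularity. Our last result is a contact counterpart of Sullivan's approximation theorem \cite{Su79}.

\begin{thm}\label{Thm_Lipschitz}
Every contact homeomorphism between closed contact manifolds is a uniform limit of homeomorphisms that are bi-Lipschitz for the Carnot--Carath\'eodory metrics.
\end{thm}

\noindent The four theorems are proved in Section \ref{Sec_Rigidity}. The argument has three steps:
\begin{enumerate}
\item We cut off a $C^0$-small embedding $\theta$ by patching together rescaled copies of $\theta$ on Whitney balls. The patch is an alternating product in which unwanted copies cancel.
\item We deduce that a $C^0$-small contact isotopy can be cut off \textit{smoothly}, with $C^0$ control that is independent of its derivatives. The lack of such control is a known difficulty in the subject; see the introduction of \cite{AIKL25}.
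\item We move local approximations along homotopies, and use the second step to glue them.
\end{enumerate}

\noindent The first step is a contact version of the deformation theorems of \v{C}ernavski\u{\i} \cite{Ce69}, Edwards--Kirby \cite{EK71} and Sullivan \cite{Su79}. Our alternating product is a many-directional variant of the wrapping, or furling, trick of Edwards and Siebenmann (see \cite{Si72}). It takes the place of the immersed tori and hyperbolic manifolds of \cite{EK71,Su79}. The third step follows Dold's proof of the covering homotopy property \cite{Do63} and Gromov's argument for flexible sheaves \cite{Gr86}. We give complete proofs of all three steps.

\section{Local models}

In this section we fix notation and record two elementary lemmas. The manifolds $M,M'$ are connected and have no boundary. Each contact manifold carries the Carnot--Carath\'eodory distance $d$ of some Euclidean metric on its contact distribution. This is a length metric which induces the usual topology, and contactomorphisms are locally bi-Lipschitz for it. We put $\|\theta\|=\sup_q d(\theta(q),q)$, the supremum being taken over the domain of $\theta$. A \textit{contact immersion} is a smooth local contactomorphism.

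\subsection{Local homeomorphisms close to a homeomorphism}

\begin{lemma}\label{Lemma_Degree}
Let $h:U\to U'$ be a homeomorphism of manifolds.
\begin{enumerate}[label=(\roman*)]
\item Let $K'$ be a compact neighbourhood of a compact set $K\subset U$. If $f$ is a local homeomorphism near $K'$ and is close enough to $h$ on $K'$, then $f$ is injective on $K$ and $h(K)\subset f(K')$.
\item There is a continuous function $\eps>0$ on $U$ such that every local homeomorphism $f:U\to U'$ with $d(f,h)<\eps$ is a homeomorphism.
\end{enumerate}
\end{lemma}

\begin{proof}
Cover $K$, respectively $U$, by a locally finite family of compact sets $E_i$. Choose them so that $E_i$ lies in the interior of a closed coordinate ball $D_i$ with $h(D_i)$ inside a chart, the family $D_i$ being locally finite too. Suppose $f$ is close to $h$ and $y$ is close to $h(E_i)$. Then all preimages of $y$ lie in the interior of $D_i$, and $f|_{D_i}$ has degree $\pm1$ at $y$. The local degree of a local homeomorphism is constant on a ball, so $y$ has exactly one preimage.
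\end{proof}

\noindent Applying (i) to a slightly larger compact set, we see that $f^{-1}$ is defined near $h(K)$ and tends to $h^{-1}$ as $f\to h$. We use this without further comment.

\subsection{The Heisenberg group}

Let $\HH=\R^n\times\R^n\times\R$, with the product
\[
(a,b,c)(x,y,z)=(a+x,\,b+y,\,c+z+b\cdot x).
\]
The contact form $\alpha=dz-y\cdot dx$ is left-invariant, and so is the distance $d$ defined by $dx^2+dy^2$ on $\ker\alpha$. The dilation $\delta_\lambda(x,y,z)=(\lambda x,\lambda y,\lambda^2z)$ is a contactomorphism which multiplies distances by $\lambda$. We write $B(q,t)$ for open balls, $B(t)=B(0,t)$, and $N_t(K)$ for the open $t$-neighbourhood of $K$. Darboux charts take values in $\HH$.

Let $\G$ be the group of \textit{similarities} $v\delta_\lambda:q\mapsto v\cdot\delta_\lambda(q)$. Its exponential map is a diffeomorphism, so we can define
\[
\gamma_t(a,b)=a\exp\big(t\log(a^{-1}b)\big),\qquad a,b\in\G,\quad t\in[0,1].
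\]
This path joins $a$ to $b$, is constant if $a=b$, and is equivariant under left and right multiplication.

The next lemma is the usual cut-off of a generating function, as in \cite{Bh01}.

\begin{lemma}\label{Lemma_Flat}
Let $\eta>0$. To each contact embedding $\varphi$ of $\overline{B(6)}$ which is $C^\infty$-close enough to the inclusion, one can assign a contactomorphism $\varphi^\flat$ of $\HH$, supported in $B(5)$, such that:
\begin{itemize}
\item[-] $\varphi^\flat$ depends continuously on $\varphi$ in the $C^\infty$-topology, and $\Id^\flat=\Id$;
\item[-] $\varphi^\flat=\varphi$ on $B(4)$;
\item[-] the germ of $\varphi^\flat$ at $q$ depends only on the restriction of $\varphi$ to $B(q,\eta)$.
\end{itemize}
\end{lemma}

\begin{proof}
Write $\varphi=(X,Y,Z)$. We can use $(x,Y,z)$ as coordinates on the graph of $\varphi$ and regard $F=Z-X\cdot Y$ as a function of them. The contact condition reads
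\[
X=-F_Y,\qquad y=-F_x/F_z.
\]
The identity corresponds to $F_0=z-x\cdot Y$. Conversely, these equations together with $Z=F+X\cdot Y$ define a contact embedding for any $F$ which is $C^2$-close to $F_0$. Fix a function $\chi$ with compact support in $B(5)$ and equal to $1$ near $\overline{B(4)}$. Let $\varphi^\flat$ be the map defined by $F_0+\chi(F-F_0)$.
\end{proof}

\section{Isotopy extension with $C^0$ control}

In this section we state the patching construction, whose proof is postponed to Section \ref{Sec_Patching}. We then use it to extend and to cut off small embeddings and isotopies.

\subsection{Patching rescaled copies of an embedding}

Consider a countable, totally ordered family of pairs $(s_i,e_i)\in\G\times\G$. Put $B_i(t)=s_i(B(t))$, and let $r_i$ be the ratio of the similarity $s_i$. We call $i$ and $j$ \textit{neighbours} if $B_i(7)$ meets $B_j(7)$. In particular, $i$ is its own neighbour.

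\begin{defn}
Let $\K\subset\G$ be compact and $m\in\N$. The family is a \textit{$(\K,m)$-datum} on an open set $\Omega\subset\HH$ if:
\begin{enumerate}[label=(\roman*)]
\item the balls $B_i(1)$ cover $\Omega$, and $B_i(7)\subset\Omega$ for all $i$;
\item each index has at most $m$ neighbours;
\item $s_i^{-1}s_j\in\K$ and $e_i^{-1}e_j\in\K$ whenever $i$ and $j$ are neighbours.
\end{enumerate}
\end{defn}

\noindent The similarity $e_i$ specifies the place from which a copy of $\theta$ is taken, and $s_i$ specifies the place where this copy is put.

\begin{prop}\label{Prop_Patching}
Given $\K$ and $m$, there are constants $R,L,C,\eps_0>0$ and a $C^\infty_{loc}$-compact set $\mathcal I$ of contactomorphisms of $\HH$ with the following property. Fix a $(\K,m)$-datum on $\Omega$. Let $\theta$ be a topological embedding into $\HH$ of an open set containing all the balls $e_i(B(R))$. Put $\theta_i=e_i^{-1}\theta e_i|_{B(R)}$, and assume that $\|\theta_i\|\leq\eps_0$ for all $i$. Then there is a homeomorphism $W(\theta)$ of $\Omega$ such that, for every $i$:
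\begin{enumerate}[label=(W\arabic*)]
\item On $B(2)$, the map $s_i^{-1}W(\theta)s_i$ is a composition of at most $L$ maps of the form $I^{-1}\theta_i^{\pm1}I$ with $I\in\mathcal I$. The maps $I$, the signs and the order do not depend on $\theta$.
\item $W(\theta)$ moves the points of $B_i(2)$ by at most $Cr_i\|\theta_i\|$.
\item If $e_j=s_j$ for all neighbours $j$ of $i$, then $W(\theta)=\theta$ on $B_i(2)$.
\end{enumerate}
\end{prop}

\noindent By (W1), $W(\theta)$ is a contactomorphism when $\theta$ is a smooth contact embedding. It depends smoothly on parameters when $\theta$ does.

We always choose the $s_i$ as follows. Let $r:\Omega\to(0,\infty)$ be $\frac1{100}$-Lipschitz, with $B(q,8r(q))\subset\Omega$ for all $q$. Take a maximal set of points $v_i$ for which the balls $B(v_i,r(v_i)/4)$ are disjoint, and put
\begin{equation}\label{Eq_Net}
s_i=v_i\delta_{r(v_i)}.
\end{equation}
By maximality, the balls $B_i(1)$ cover $\Omega$. Neighbours satisfy $r_i/2<r_j<2r_i$, so a comparison of Haar volumes bounds their number. Thus all the conditions on the $s_i$ hold, with $\K$ and $m$ depending only on $n$.

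\begin{lemma}\label{Lemma_Extension}
There are constants $R_1,C,\eps_0$ such that every contact embedding $\theta:B(R_1)\to\HH$ with $\|\theta\|\leq\eps_0$ agrees on $B(1)$ with a contactomorphism $\widehat\theta$ of $\HH$ satisfying $\|\widehat\theta\|\leq C\|\theta\|$.
\end{lemma}

\begin{proof}
Use \eqref{Eq_Net} with $\Omega=\HH$ and $r\equiv1$. Put $e_i=s_i$ if $d(0,v_i)\leq16$, and $e_i=\Id$ otherwise. Take $R_1=R+16$ and $\widehat\theta=W(\theta)$.
\end{proof}

\begin{prop}\label{Prop_Cutoff}
There are constants $A,C,\eps_0$, depending only on $n$, with the following property. Let $K\subset\HH$ be compact, let $\rho>0$, and put $\Omega=N_{200\rho}(K)$. Let $\theta:N_{A\rho}(K)\to\HH$ be a topological embedding with $\|\theta\|\leq\eps_0\rho$. Then there is a homeomorphism $W(\theta)$ of $\HH$, equal to the identity outside $\Omega$, such that:
\begin{enumerate}[label=(\roman*)]
\item $W(\theta)=\theta$ on $N_\rho(K)$, and $\|W(\theta)\|\leq C\|\theta\|$;
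\item $W(\theta)=\Id$ near each point $q\in\Omega$ such that $\theta=\Id$ on $B(q,A\rho)\cap N_{A\rho}(K)$;
\item if $\theta$ is locally bi-Lipschitz, then $W(\theta)$ is bi-Lipschitz.
\end{enumerate}
\end{prop}

\begin{proof}
Write $D(q)=d(q,\HH\setminus\Omega)$. Use \eqref{Eq_Net} with
\[
r=\min(\rho,D/100),\qquad e_i=v_i\delta_\rho .
\]
For neighbours, $e_i^{-1}e_j$ is a translation of length at most $14$, so this is a datum with constants depending only on $n$. Take $A=R+201$. We have $\|\theta_i\|\leq\|\theta\|/\rho$, so Proposition \ref{Prop_Patching} applies. After decreasing $\eps_0$, (W2) gives
\begin{equation}\label{Eq_Decay}
d(W(\theta)(q),q)\leq C\,r(q)\,\|\theta\|/\rho\leq r(q).
\end{equation}
Therefore $W(\theta)$ extends by the identity to a homeomorphism of $\HH$. Since $e_j=s_j$ whenever $v_j\in N_{100\rho}(K)$, (W3) gives (i). Property (ii) follows from (W1).

In case (iii), (W1) shows that $W(\theta)$ and its inverse are locally Lipschitz on $\Omega$, with a uniform constant. This gives the Lipschitz estimate for two points $q,q'$ joined by a geodesic in $\Omega$. If a geodesic from $q$ to $q'$ is not contained in $\Omega$, then $d(q,q')\geq D(q)+D(q')$, and the estimate follows from \eqref{Eq_Decay}. The same argument applies to the inverse.
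\end{proof}

\subsection{Smooth isotopies}

Even for smooth $\theta$, the map $W(\theta)$ need not be smooth along $\partial\Omega$. When $\theta$ is the end of a small isotopy, this defect can be removed.

\begin{theorem}\label{Thm_Extension}
Let $K\subset U\subset M$ with $K$ compact and $U$ open, and let $O$ be a neighbourhood of a closed set $Z\subset M$. There are constants $\eps,C>0$, neighbourhoods $K'$ of $K$ and $Z'$ of $Z$, and a compact set $U'\subset U$, with the following property.

Let $P$ be a manifold and $\kappa:P\to(0,\infty)$ a continuous function. Let $\theta_{p,t}:U\to M$, $(p,t)\in P\times[0,1]$, be a smooth family of contact immersions with
\[
\theta_{p,0}=\Id,\qquad \theta_{p,t}=\Id\ \text{ on }O\cap U,\qquad \mu(p):=\sup_t\|\theta_{p,t}\|\leq\eps.
\]
Then there is a smooth family of contactomorphisms $\Theta_{p,t}$ of $M$, supported in $U'$, with
\[
\Theta_{p,0}=\Id,\qquad \Theta_{p,t}=\theta_{p,t}\ \text{ on }K',\qquad \Theta_{p,t}=\Id\ \text{ on }Z',\qquad \|\Theta_{p,t}\|\leq C\mu(p)+\kappa(p).
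\]
\end{theorem}

\begin{proof}
Assume first that $K$ lies in a Darboux chart, and work in $\HH$. Choose $\rho$ so small that $N_{2A\rho}(K)\subset U$, and that $O$ contains $B(q,A\rho)$ for all $q\in\overline\Omega$ near $Z$. By Lemma \ref{Lemma_Degree}, the $\theta_{p,t}$ embed $N_{A\rho}(K)$ if $\eps$ is small. Let $W_{p,t}=W(\theta_{p,t})$ be given by Proposition \ref{Prop_Cutoff}. On $\Omega$ this is a smooth contact isotopy starting at the identity. Let $H_{p,t}$ be its Hamiltonian. It vanishes on a fixed neighbourhood of $Z$.

The $e_i$ lie in a compact subset of $\G$. By (W1), the isotopies $s_i^{-1}W_{p,t}s_i$ therefore have bounded derivatives of each order in space and time, uniformly in $i$ and locally uniformly in $p$. Hence the rescaled Hamiltonians $r_i^{-2}H_{p,t}\circ s_i$ are $C^1$-bounded on $B(1)$, with the same uniformity.

Take a partition of unity $\phi_i$ subordinate to the balls $B_i(2)$, with uniformly bounded derivatives in the charts $s_i$. Take a smooth function $\psi:[0,\infty)\to[0,1]$ equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. For a smooth function $\sigma:P\to(0,\rho/8)$, to be chosen below, set
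\[
\beta_p=\sum_i\psi\big(r_i/\sigma(p)\big)\,\phi_i .
\]
This function has compact support in $\Omega$, and equals $1$ where $r\geq4\sigma(p)$. Its derivatives in the charts $s_i$ are bounded independently of $\sigma$. Let $\Theta_{p,t}$ be the contact isotopy generated by $\beta_pH_{p,t}$. We estimate it in two regions.

\begin{itemize}
\item If $r(q)\geq8\sigma(p)$, then by \eqref{Eq_Decay} the path $W_{p,t}(q)$ stays in $\{r\geq4\sigma(p)\}$. Thus $\Theta_{p,t}(q)=W_{p,t}(q)$. This applies to all $q\in N_\rho(K)$.
\item In the charts $s_i$, the speed of $\Theta_{p,t}$ is bounded independently of $i$ and $\sigma$. So a trajectory needs a definite time to go from $B_i(1)$ to the complement of $B_i(2)$. In unit time it is therefore contained in a chain of neighbouring balls of bounded length. It follows that $d(\Theta_{p,t}(q),q)\leq V(p)r(q)$, where $V$ is locally bounded and independent of $\sigma$. If $r(q)<8\sigma(p)$, this is at most $8V(p)\sigma(p)$.
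\end{itemize}
Choosing $\sigma$ with $8V\sigma\leq\kappa$ proves the theorem in a chart.

In general, write $K=K_1\cup\dots\cup K_l$ with each $K_j$ compact and contained in a Darboux chart, and use induction on $l$. Suppose $\Theta$ has been constructed for $K_1\cup\dots\cup K_{l-1}$, with $\kappa$ replaced by a much smaller function. The family $\Theta_{p,t}^{-1}\theta_{p,t}$ is small, and is the identity on a fixed neighbourhood of $Z\cup K_1\cup\dots\cup K_{l-1}$. Apply the first case to this family, this closed set and $K_l$. If $\Theta'$ is the result, then $\Theta_{p,t}\Theta'_{p,t}$ is the required family.
\end{proof}

\section{Formal approximations}

In this section we show that local approximations of a contact homeomorphism $h:M\to M'$ can be moved along homotopies, and then glued. We need both sequences and paths of approximations. So let $S$ be either $\N$ or $[0,\infty)$, and let $\overline S=S\cup\{\infty\}$ be its one-point compactification.

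\begin{defn}\label{Def_Formal}
Let $f:P\to M$ be a smooth map. An \textit{$S$-approximation of $h$ along $f$} is a continuous map
\[
(p,x,s)\longmapsto\theta_{p,s}(x)\in M',
\]
defined on a neighbourhood of $\{(p,f(p),\infty)\mid p\in P\}$ in $P\times M\times\overline S$, such that:
\begin{enumerate}[label=(\roman*)]
\item $\theta_{p,\infty}=h$;
\item the map is smooth on $\{s<\infty\}$, and $\theta_{p,s}$ is a contact immersion for $s<\infty$.
\end{enumerate}
Only the germ along this closed set matters. When $f$ is the inclusion of an open set $V\subset M$, we speak of a \textit{formal $S$-approximation on $V$}. It is \textit{holonomic near} $Z\subset V$ if it is independent of $p$ on a neighbourhood of $\{(x,x,\infty)\mid x\in Z\}$. If it is holonomic near all of $V$, we call it \textit{genuine} and write it as $a_s(x)$.
\end{defn}

\noindent The formal approximations of the introduction are those with $S=\N$. By Lemma \ref{Lemma_Degree} and a diagonal argument, $h$ is approximable on $V$ exactly when it has a genuine $\N$-approximation on $V$.

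\subsection{Local existence and homotopy invariance}

\begin{lemma}\label{Lemma_Path}
For both choices of $S$, every point of $M$ has a neighbourhood on which $h$ has a genuine $S$-approximation.
\end{lemma}

\begin{proof}
For $S=\N$ this is the definition of a contact homeomorphism. Let $S=[0,\infty)$. After dilating a Darboux chart centred at the point, we have contact embeddings $b_k$ of $B(R_1+3)$ converging uniformly to $h$. Fix a small $\eta>0$. We construct contact embeddings $a_j$ of $B(R_1+1)$ with $d(a_j,h)<2^{-j}\eta$, starting with some $b_k$.

Given $a_j$, choose $b=b_k$ with $d(b,h)<2^{-j-2}\eta$, and put $\theta=b^{-1}a_j$ on $B(R_1)$. By uniform continuity of $h^{-1}$ on compact sets, $\|\theta\|\leq\omega_j$, where $\omega_j\to0$ and $\sup_j\omega_j$ is as small as we wish if $\eta$ is small. Let $\widehat\theta$ be given by Lemma \ref{Lemma_Extension}, and consider the path
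\[
b\circ\delta_t\,\widehat\theta\,\delta_t^{-1},\qquad 0<t\leq1.
\]
Since $\|\delta_t\widehat\theta\delta_t^{-1}\|\leq tC\omega_j$, it is defined on $B(R_1+1)$, and it is uniformly close to $h$ when $j$ is large. For $t=1$ it agrees with $a_j$ on $B(1)$. For $t$ small enough it is within $2^{-j-1}\eta$ of $h$, and we take this map as $a_{j+1}$. Concatenating these paths on $B(1)$, with parametrizations that are stationary near the endpoints, gives the result.
\end{proof}

\begin{prop}\label{Prop_Homotopy}
Let $f_0,f_1:P\to M$ be homotopic smooth maps. If $h$ has an $S$-approximation along $f_0$, then it has one along $f_1$.
\end{prop}

\begin{proof}
Call a Darboux chart \textit{good} if $h$ has a genuine $S$-approximation on it. Good charts cover $M$ by Lemma \ref{Lemma_Path}.

We first describe an elementary move. Suppose $f$ and $f'$ take values in a good chart with approximation $a_s$. Let $T_p$ be the left translation in this chart which sends $f(p)$ to $f'(p)$. If $\theta$ is an approximation along $f$, then
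\[
\theta'_{p,s}=\big(a_sT_pa_s^{-1}\big)\circ\theta_{p,s}\circ T_p^{-1}
\]
is an approximation along $f'$, because its limit is $hT_ph^{-1}hT_p^{-1}=h$. Over an open set where $f=f'$, the germs $\theta$ and $\theta'$ coincide. So the move also makes sense if $f=f'$ outside a closed set $E\subset P$, and $f(E)\cup f'(E)$ lies in one good chart.

Now let $F:P\times[0,1]\to M$ be a smooth homotopy. Choose a smooth $\tau:P\to(0,1]$ such that $F(p,\cdot)$ maps each interval of length $\tau(p)$ into a good chart. Let $\psi:[0,\infty)\to[0,1]$ be smooth and non-decreasing, with $\psi(0)=0$, $\psi'\leq1$, and $\psi=1$ on $[2,\infty)$. Put $t_i(p)=\psi(i\tau(p))$.

For each $i\geq1$, choose a locally finite partition of unity $\mu_1,\mu_2,\dots$ on $P$ such that, for each $k$, a single good chart contains $F(p,[t_{i-1}(p),t_i(p)])$ for all $p\in\operatorname{supp}\mu_k$. We pass from the level $t_{i-1}$ to the level $t_i$ through the levels
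\[
t_{i-1}+(\mu_1+\dots+\mu_k)(t_i-t_{i-1}),\qquad k=1,2,\dots
\]
Each passage is an elementary move. Near a given point of $P$ only finitely many moves act, and the final level is $1$.
\end{proof}

\subsection{The $h$-principle}

\begin{prop}\label{Prop_Holonomic}
If $h$ has a formal $S$-approximation on an open set $V$, then it has a genuine one on $V$.
\end{prop}

\begin{proof}
Cover $V$ by a locally finite family of compact sets, each contained in a Darboux chart. It suffices to prove the following. If $\theta$ is holonomic near a compact set $Z$, and $K\subset V$ is a compact subset of a Darboux chart, then $\theta$ can be made holonomic near $Z\cup K$ by changing it only for $x$ in a given neighbourhood of $K$.

We use the Euclidean norm $|\cdot|$ of the chart, and write $v$ for the parameter. By compactness, there are $r>0$, $s_0$ and a neighbourhood $O$ of $Z$ such that $\theta_{v,s}(x)$ is defined whenever
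\begin{equation}\label{Eq_Range}
\operatorname{dist}(x,K)<r,\qquad |v-x|<r,\qquad s>s_0,
\end{equation}
and is independent of $v$ in this range if $x\in O$. We take $r$ small enough for all that follows to happen in the given neighbourhood of $K$.

Let $l=2^{2n+1}$. Cover $K$ by finitely many closed cubes $Q$ of a grid, each meeting $K$, of diameter $\rho<r/(3l+3)$. Let $Q^+$ and $2Q$ be the concentric cubes, respectively open and closed, with sides $3/2$ and $2$ times as long. Split the cubes into $l$ classes according to the parities of their positions. Within a class, the $Q^+$ are disjoint. Let $Z_j$ be the union of $Z$ and the cubes of the first $j$ classes, and put $r_j=r-3j\rho$.

We arrange by induction on $j$ that $\theta_{v,s}(x)$ is defined in the range \eqref{Eq_Range}, with $|v-x|<r$ replaced by $|v-x|<r_j$, and is independent of $v$ in this range for $x$ in a neighbourhood of $Z_j$. The number $s_0$ may increase at each step.

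Assume this for $j$, and let $Q$ be a cube of class $j+1$, with centre $w$. For $|v-w|\leq r_j-2\rho$, put $v_t=(1-t)v+tw$. Then $|v_t-x|<r_j$ for all $x\in2Q$. For large $s$ we may therefore define
\[
\varphi_{v,s,t}=\theta_{v,s}^{-1}\circ\theta_{v_t,s}\qquad\text{on }Q^+ .
\]
These isotopies start at the identity, and are the identity on a fixed neighbourhood of $Z_j$. They converge to the identity as $s\to\infty$, uniformly in $v$ and $t$.

Apply Theorem \ref{Thm_Extension} to $Q\subset Q^+$ and the closed set $Z_j$, with parameter $(v,s)$ and $\kappa=1/(1+s)$. We obtain contactomorphisms $\Phi_{v,s}$, supported in a fixed compact subset of $Q^+$, which tend to the identity as $s\to\infty$. They equal $\varphi_{v,s,1}$ on a fixed neighbourhood of $Q$, and the identity on a fixed neighbourhood of $Z_j$.

On $Q^+$, replace $\theta_{v,s}$ by $\theta_{v,s}\Phi_{v,s}$. The new family is defined for $|v-x|<r_{j+1}$, and still converges to $h$. It is unchanged near $Z_j$. Near $Q$ it equals $\theta_{w,s}$, which does not depend on $v$. Doing this for all the cubes of class $j+1$ completes the induction.
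\end{proof}

\section{$C^0$-Rigidity of contact structures}\label{Sec_Rigidity}

In this section we prove the theorems of the introduction. Theorems \ref{Thm_Contractible} and \ref{Thm_hPrinciple} follow from the previous section. Theorem \ref{Thm_Spheres} also requires a statement about isolated singularities.

\subsection{Proof of Theorems \ref{Thm_Contractible} and \ref{Thm_hPrinciple}}

\begin{proof}[Proof of Theorem \ref{Thm_hPrinciple}]
Part (i) is Proposition \ref{Prop_Holonomic} with $S=\N$. For (ii), let $g:V\to U$ be a smooth map which is homotopic in $M$ to the inclusion. A genuine approximation $a_s$ on $U$ gives the approximation $\theta_{p,s}=a_s$ along $g$. Proposition \ref{Prop_Homotopy} turns it into a formal approximation on $V$, and (i) applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm_Contractible}]
Take $S=[0,\infty)$. By Lemma \ref{Lemma_Path}, $h$ has an $S$-approximation along a constant map $U\to M$. Propositions \ref{Prop_Homotopy} and \ref{Prop_Holonomic} then give a genuine $S$-approximation $a_s$ on $U$. Decrease $\eps$ so that $\eps$-close maps take values in $h(U)$, and so that Lemma \ref{Lemma_Degree}(ii) applies to $h:U\to h(U)$. It remains to find a contact immersion of $U$ which is $\eps$-close to $h$.

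Exhaust $U$ by compact codimension-zero submanifolds $M_1\subset\operatorname{int}M_2\subset\cdots$. Choose disjoint, relatively compact, two-sided collars $U_j\subset M_{j+1}$ of the hypersurfaces $\partial M_j$. Choose $s_1<s_2<\cdots$ such that, for all $s\geq s_j$, the map $a_s$ is defined near $M_{j+2}$ and is as close to $h$ there as the next step requires. On $U_j$ consider the isotopy
\[
\varphi_{j,t}=a_{s_j}^{-1}\circ a_{s_j+t(s_{j+1}-s_j)} .
\]
Its size tends to zero as $s_j\to\infty$, whatever the later choice of $s_{j+1}$. So Theorem \ref{Thm_Extension} gives a contactomorphism $\Phi_j$, as small as we wish, which is compactly supported in $U_j$ and equals $\varphi_{j,1}$ near $\partial M_j$.

Put $M_0=\emptyset$ and define $f=a_{s_j}\Phi_j$ on $M_j\setminus M_{j-1}$. Near $\partial M_j$, the formulas on both sides equal $a_{s_{j+1}}$. Hence $f$ is a contact immersion, and it is $\eps$-close to $h$ if the $s_j$ are large enough.

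The two special cases follow by taking $U=M$, after lifting $h$ to the universal covers in the aspherical case.
\end{proof}

\subsection{Proof of Theorem \ref{Thm_Spheres}}

\begin{prop}\label{Prop_Removable}
Let $h:M\to M'$ be a homeomorphism between closed contact manifolds which is a contactomorphism on the complement of a point $p$. Then $h$ is a contact homeomorphism.
\end{prop}

\begin{proof}
Let $\psi^t$ be a contact flow on $M$ with $\psi^1(p)\neq p$, and consider the continuous flow $F^t=h\psi^th^{-1}$. We have $h=F^1\circ(h\psi^{-1})$, and $h\psi^{-1}$ is a smooth contact embedding near $p$. It thus suffices to approximate $F^1$ uniformly by contactomorphisms of $M'$.

Fix a large integer $N$. Put $F=F^{1/N}$ and $\Gamma=\{F^{-t}(h(p))\mid0\leq t\leq1/N\}$. For every open neighbourhood $T$ of $\Gamma$, there is a contactomorphism $c_T$ of $M'$ which equals $F$ outside $T$. Indeed, by cutting off the Hamiltonian of $\psi^{-t}$, we find a contactomorphism $k$, supported in $h^{-1}(T)$, with $k=\psi^{-1/N}$ near $p$. Then $\psi^{1/N}k$ is the identity near $p$, so $c_T=h\psi^{1/N}kh^{-1}$ is smooth.

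We now perturb the iteration of $F$ so that no point meets $\Gamma$ twice. For contactomorphisms $u_1,\dots,u_N$ of $M'$, set $E_0=\Id$ and $E_j=u_jFE_{j-1}$. The map $F$ is a diffeomorphism away from two points. So $\Gamma$, and its images under compositions of $F$ and the $u_j$, are countable unions of smooth curves and points. We have $\dim M'\geq3$, and near the identity there is a finite-dimensional family of contactomorphisms whose evaluation map at each point is a submersion. By Sard's theorem we can therefore choose the $u_j$ successively, as close to the identity as we wish, so that the compact sets
\[
E_j^{-1}(\Gamma),\qquad 0\leq j<N,
\]
are pairwise disjoint. We choose them so close to the identity that $E_NE_j^{-1}$ is within $1/N$ of $F^{1-j/N}$ for every $j$. Then each $E_NE_j^{-1}(\Gamma)$ lies within $1/N$ of an orbit segment of $F^t$ of duration $1/N$. Its diameter tends to zero as $N\to\infty$, uniformly in $j$.

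Take $T$ so thin that the sets $Y_j=E_j^{-1}(T)$ are still disjoint, and that $E_N(Y_j)$ lies within $1/N$ of $E_NE_j^{-1}(\Gamma)$. Define contactomorphisms by $C_0=\Id$ and $C_j=u_jc_TC_{j-1}$. By induction on $j$, we have $C_j=E_j$ outside $Y_0\cup\dots\cup Y_{j-1}$, and $C_j(Y_i)=E_j(Y_i)$ for all $i$. Hence $d(C_N,E_N)\leq\max_j\operatorname{diam}E_N(Y_j)$, and $C_N\to F^1$ as $N\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm_Spheres}]
The choice of the removed points is irrelevant, since contactomorphisms act transitively. If $h:\Sigma\to\Sigma'$ is a contact homeomorphism, apply Theorem \ref{Thm_Contractible} to the contractible open set $\Sigma\setminus\{p\}$. Conversely, a contactomorphism between the complements of points extends to a homeomorphism of their one-point compactifications. This extension is a contact homeomorphism by Proposition \ref{Prop_Removable}.
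\end{proof}

\subsection{Proof of Theorem \ref{Thm_Lipschitz}}

\begin{proof}
Cover $M$ by compact sets $K_1,\dots,K_l$, each contained in a Darboux chart on which $h$ is a uniform limit of contact embeddings. We show by induction that, on a neighbourhood of $Z=K_1\cup\dots\cup K_j$, the map $h$ is a uniform limit of locally bi-Lipschitz local homeomorphisms $f_s$.

Let $a_s\to h$ be contact embeddings of the chart containing $K_{j+1}$. The maps $\theta_s=a_s^{-1}f_s$ converge to the identity near $K=Z\cap K_{j+1}$. By Proposition \ref{Prop_Cutoff}, with a fixed small $\rho$, there are bi-Lipschitz homeomorphisms $W(\theta_s)\to\Id$, supported in the chart and equal to $\theta_s$ on $N_\rho(K)$. The maps $f_s$ near $Z$ and $a_sW(\theta_s)$ near $K_{j+1}$ agree on $N_\rho(K)$. So they define the required sequence on a fixed neighbourhood of $Z\cup K_{j+1}$.

At the last step, Lemma \ref{Lemma_Degree} shows that $f_s$ is a homeomorphism for large $s$. It is bi-Lipschitz because $M$ and $M'$ are compact.
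\end{proof}

\section{Proof of Proposition \ref{Prop_Patching}}\label{Sec_Patching}

In this section we construct $W(\theta)$. Put $G_j=e_js_j^{-1}$. The copy of $\theta$ that we wish to place on $B_j(1)$ is $G_j^{-1}\theta G_j$. We first interpolate between the maps $G_j$ in many small steps. We then multiply the resulting copies of $\theta$ with alternating exponents.

\subsection{Interpolating between the similarities}

Fix an index $i$, and let $j_1<\dots<j_l$ be its neighbours, so that $l\leq m$. For $\lambda\in[0,1]^l$ define
\[
G^{(0)}=G_i,\qquad G^{(\nu)}=\gamma_{\lambda_\nu}\big(G^{(\nu-1)},G_{j_\nu}\big),\qquad G(\lambda)=G^{(l)}.
\]
We call $G^{(0)}$ the \textit{initial value}. Write
\[
\varphi^{\flat_\nu}=s_{j_\nu}\big(s_{j_\nu}^{-1}\varphi\, s_{j_\nu}\big)^\flat s_{j_\nu}^{-1}
\]
for the cut-off of Lemma \ref{Lemma_Flat} in the chart $s_{j_\nu}$.

Let $N$ be a large integer. For $c\in\{0,\frac12,1,\dots,N\}^l$, denote by $c^{\nu\pm}$ the result of adding $\pm\frac12$ to $c_\nu$. We define contactomorphisms $I(c)$ of $\HH$ by induction on the number of non-integer coordinates of $c$. If there are none, put $I(c)=G(c/N)$. Otherwise, let $c_\nu$ be the last one, and put
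\begin{equation}\label{Eq_I}
I(c)=I(c^{\nu-})\circ\Big(I(c^{\nu-})^{-1}I(c^{\nu+})\Big)^{\flat_\nu}.
\end{equation}

The \textit{normalized} maps $e_i^{-1}I(c)s_i$ depend only on the elements $s_i^{-1}s_{j_\nu}$ and $e_i^{-1}e_{j_\nu}$ of the compact set $\K$, and they do so continuously. By the same induction, they approach $e_i^{-1}G(c/N)s_i$ in $C^\infty_{loc}$ as $N\to\infty$, uniformly in $c$ and in these elements. Thus \eqref{Eq_I} makes sense for a value of $N$ depending only on $\K$, $m$ and the constant $\eta$ of Lemma \ref{Lemma_Flat}. For this $N$, the normalized maps lie in a compact set $\mathcal I$.

\begin{lemma}\label{Lemma_I}
If $\eta$ is small and $N$ is large, in terms of $\K$ and $m$, then:
\begin{enumerate}[label=(I\arabic*)]
\item Setting $c_\nu=0$ gives the family obtained by deleting $j_\nu$ from the list.
\item If $c_\nu=N$, then $I(c)$ depends neither on $c_1,\dots,c_{\nu-1}$ nor on the initial value.
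\item If $c_\nu$ is not an integer, then
\[
I(c)=I(c^{\nu+})\ \text{ on }B_{j_\nu}(3),\qquad I(c)=I(c^{\nu-})\ \text{ outside }B_{j_\nu}(6).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Properties (I1) and (I2) hold for $G(\lambda)$, because $\gamma_0(a,b)=a$ and $\gamma_1(a,b)=b$. They pass through \eqref{Eq_I} by induction. For (I2) we use $\Id^\flat=\Id$, which shows that \eqref{Eq_I} returns the common value when its two inputs coincide.

If $c_\nu$ is the last non-integer coordinate, the identities in (I3) hold on $B_{j_\nu}(4)$ and outside $B_{j_\nu}(5)$. Otherwise, let $c_{\nu'}$, with $\nu'>\nu$, be the last one. Then $I(c)$ and $I(c^{\nu\pm})$ are all defined by \eqref{Eq_I} in the direction $\nu'$, and by induction their inputs satisfy the corresponding identities. By the locality in Lemma \ref{Lemma_Flat}, the outputs satisfy these identities on slightly smaller sets. In units of $r_{j_\nu}$, the loss is as small as we wish if $\eta$ is small and $N$ is large. It is incurred at most $m$ times, which proves (I3).
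\end{proof}

\subsection{The alternating product}

Choose $R$ with $I(B(8))\subset B(R-2)$ for all $I\in\mathcal I$. If $\eps_0$ is small, the maps
\[
T(c)=I(c)^{-1}\,\theta\,I(c)
\]
and their inverses are defined on $B_i(7)$. The elements of $\mathcal I$ and their inverses are uniformly Lipschitz on bounded sets. So $T(c)^{\pm1}$ moves points by at most a constant times $r_i\|\theta_i\|$.

To a family of maps $X(k)$, $k\in\{0,\frac12,\dots,N\}$, we associate the product
\begin{equation}\label{Eq_Word}
X(0)\cdot\Big(X(0)^{-1}X(\tfrac12)\Big)\Big(X(1)^{-1}X(\tfrac32)\Big)\cdots\Big(X(N-1)^{-1}X(N-\tfrac12)\Big).
\end{equation}
If each $X(k+\frac12)$ is replaced by $X(k)$, this word reduces to $X(0)$. If each $X(k+\frac12)$ is replaced by $X(k+1)$, it reduces to $X(N)$.

Apply \eqref{Eq_Word} to the family $T(c)$ in the variable $c_1$, with the other variables fixed. Apply it to the resulting family in the variable $c_2$, and so on. After $l$ steps we obtain a word $W_i$ in the letters $T(c)^{\pm1}$, of length at most $L=(2N+1)^m$.

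All partial products of $W_i$ and of its inverse move points by at most $Cr_i\|\theta_i\|$, where $C$ depends only on $\K$ and $m$. Choose $\eps_0$ so that this is less than $r_j/10$ for every neighbour $j$ of $i$. Then $W_i$ and its inverse word are defined on $B_i(6)$.

\begin{lemma}\label{Lemma_Consistent}
We have $W_i=W_{i'}$ on $B_i(2)\cap B_{i'}(2)$.
\end{lemma}

\begin{proof}
Let $q\in B_i(2)\cap B_{i'}(2)$. When $W_i$ is evaluated at $q$, the input and the output of every letter lie within $r_{j_\nu}/10$ of $q$, for each $\nu$. By (I3) we can therefore make the following substitutions in all letters without changing $W_i(q)$.
\begin{itemize}
\item If $q\notin B_{j_\nu}(7)$, round $c_\nu$ down. The $\nu$-th product \eqref{Eq_Word} then reduces to its value at $c_\nu=0$.
\item If $q\in B_{j_\nu}(2)$, round $c_\nu$ up. The $\nu$-th product then reduces to its value at $c_\nu=N$.
\end{itemize}
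Let $J=\{j\mid q\in B_j(7)\}$. Every element of $J$ is a neighbour of both $i$ and $i'$. By the first substitution and (I1), the point $W_i(q)$ is given by our construction for the ordered list $J$, with initial value $G_i$. Likewise, $W_{i'}(q)$ is given by the construction for the same list, with initial value $G_{i'}$.

Now $i\in J$ and $q\in B_i(2)$. By the second substitution, in both words we may set the coordinate belonging to $i$ equal to $N$. By (I2), the remaining letters do not depend on the initial value. Hence $W_i(q)=W_{i'}(q)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Prop_Patching}]
By Lemma \ref{Lemma_Consistent}, the maps $W_i|_{B_i(2)}$ define a local homeomorphism $W(\theta):\Omega\to\Omega$. Properties (W1) and (W2) hold by construction. Under the assumption of (W3), all the $I(c)$ are the identity and all the $T(c)$ equal $\theta$, so $W_i=\theta$.

Suppose $W(\theta)(q)=W(\theta)(q')$, where $q\in B_i(1)$, $q'\in B_{i'}(1)$ and $r_{i'}\leq r_i$. Then $d(q,q')<r_i/5$. So both points lie in $B_i(2)$, where $W_i$ is injective, and $q=q'$. Finally, the inverse word of $W_i$ maps $B_i(1)$ into $B_i(2)$, so the image of $W(\theta)$ contains every $B_i(1)$. Thus $W(\theta)$ is a homeomorphism of $\Omega$.
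\end{proof}

\end{document}
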